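\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\Pol}{{\mathcal P}}
\newcommand{\Wd}{{\mathcal D}}
\newcommand{\bc}{{\bf c}}
\newcommand{\by}{{\bf y}}
\newcommand{\be}{{\bf e}}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\pf}{\noindent\underline{Proof:} }
\newcommand{\eproof}{\hspace{.1in}\rule{.1in}{.1in}\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}

\begin{document}

\begin{center}
{\LARGE The tangency problem for spheres\\[4pt] in all dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

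\section{Introduction}

In this paper we determine the exponent in the tangency problem for spheres in every dimension. The problem goes back to Wolff \cite{W1}, \cite{W2}, who met it in his work on circular maximal functions. He observed that the cell decompositions of \cite{cells} bound the number of tangencies among $N$ circles by $N^{3/2+\eps}$, and he proposed $4/3$ as the true exponent. Schlag \cite{Sch} worked out examples showing that nothing smaller is possible.

In $\R^d$ with $d\ge3$ one has to decide what to count. A unit sphere centered on a circle of radius $2$ touches the sphere of radius $\sqrt{4+h^2}-1$ centered at height $h$ on the axis of that circle. So $N$ spheres can have $N^2/4$ points of tangency. Our first theorem shows that this degeneracy disappears as soon as three spheres are required to touch. A {\em contact element} is a point together with a hyperplane through it. A sphere contains the element if it passes through the point and is tangent there to the hyperplane.

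\begin{theorem}\label{thm:triple}
Let $d\ge2$ and $\eps>0$. For any $N$ spheres in $\R^d$, the number of contact elements contained in at least three of them is at most
\[ C_{d,\eps}\,N^{2-\frac{2}{d+1}+\eps}. \]
The same bound holds for the number of light rays that contain at least three of $N$ given points of Minkowski space $\R^{d+1}$.
\end{theorem}

\noindent For pairs there is a covering theorem, with no loss of $N^\eps$.

\begin{theorem}\label{thm:cover}
Given $N$ spheres in $\R^d$, $d\ge2$, one can assign to each sphere $S$ a polynomial $P_S$ of degree at most $C_d\,N^{1/(d+1)}$, not identically zero on $S$, so that $P_SP_{S'}$ vanishes at the point of tangency of any two tangent spheres $S,S'$. In particular, $N$ circles in the plane have $O(N^{4/3})$ points of tangency.
\end{theorem}

\noindent Neither theorem has a nondegeneracy or separation hypothesis. Both exponents are best possible for every $d$, see Section~\ref{sec:ex}.

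In the plane, Ellenberg, Solymosi and Zahl \cite{ESZ} proved the bound $O(N^{3/2})$, and Maldague and Ortiz \cite{MO} obtained the exponent $25/18$ for well-spaced circles. The recent estimate of Chan and Zheng \cite{CZ} for lenses gives $13/9$ in general. For $d=3$ the exponent $3/2$ is due to Zahl \cite{Z}, who used Lie's line--sphere correspondence. For general $d$, Crowley and Vitturi \cite{CV} bounded the number of tangent pairs with exponent $2-1/d$, under a nondegeneracy condition. The recent solutions of the distinct distances problem in higher dimensions \cite{TYZa}, \cite{OAI} concern a related question, since pairs of equal distances are null pairs for a quadratic form of split signature. We deal only with exact tangencies, and do not prove Wolff's conjecture for $\delta$-tangency rectangles.

The source of the exponent is as follows. The contact elements of a sphere form a variety of dimension $d-1$ in a space of dimension $2d-1$. Any $N$ such varieties lie on a hypersurface of degree about $N^{1/d}$, and this accounts for the exponent $2-1/d$. To reach $N^{1/(d+1)}$ one needs another coordinate. It should have controlled degree on each sphere, and take the same value on two spheres where they touch. We find one by reducing modulo $p^2$ for a very large prime $p$: it is a combination of Fermat quotients. It has degree about $p$, and we compensate by using polynomials that vanish to order about $p$. The main work is to show that the new coordinate is independent of the old ones, even when the tangencies concentrate on subvarieties of high degree.

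Fermat quotients were used as coordinates by Buium \cite{Bu} in diophantine geometry, and their connection with the Cartier operator is the one exploited by Deligne and Illusie \cite{DI}. Lifting to contact elements is the starting point of \cite{ESZ}, and differentiation along such lifts appears in Lewko's proof of the Szemer\'edi--Trotter theorem \cite{Lew}. We keep track of leading forms in the manner of Tidor, Yu and Zhao \cite{TYZh}, and differentiate base loci as in Ein, K\"uchle and Lazarsfeld \cite{EKL}. The flags of Section~\ref{sec:triple} are in the spirit of Walsh \cite{Wal}.

Throughout, $m=d-1$ and $n=2m+1$. Constants implicit in $\les$ depend only on $d$ unless we say otherwise. They never depend on $p$.

\section{Legendrian lifts and Fermat quotients}\label{sec:lift}

An oriented sphere is a point $(\bc,r)\in\R^d\times\R$, and an oriented contact element is a pair $(\by,\be)\in\R^d\times S^{d-1}$. The first contains the second if $\bc=\by+r\be$. Thus oriented contact elements are the same as light rays. Taking every sphere with both orientations only doubles $N$, so we work with oriented objects.

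After a rotation, every contact element shared by two of our spheres has
\[ \be=\be(x):=\frac{(2x,\,|x|^2-1)}{1+|x|^2} \]
for some $x\in\R^m$. Attach to $(\bc,r)$ the function $f(x)=(1+|x|^2)(\bc\cdot\be(x)-r)$. This is a linear bijection onto the space of polynomials
\begin{equation}\label{eq:parab}
f(x)=a|x|^2+b\cdot x+c .
\end{equation}
If $\bc=\by+r\be(x_0)$, then $f$ agrees to first order at $x_0$ with $(1+|x|^2)\,\by\cdot\be(x)$, and this $1$-jet determines $\by$. So contact elements become points $\zeta=(x,\xi,z)\in\R^n$, and those contained in a given sphere form the {\em leaf}
\[ \Lambda_f=\{(x,\nabla f(x),f(x))\}. \]
From now on $\F$ is a set of $N$ real polynomials \eqref{eq:parab}. A {\em node} is a point on at least two leaves. Two leaves through a node have different coefficients $a$, and have no other common point. For a set $T$ of nodes, $T_f$ denotes the set of $x$-coordinates of the points of $T\cap\Lambda_f$.

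The next definition makes sense over any algebraically closed field.

\begin{defi}\label{def:rich}
Let $T$ be a set of nodes, $\zeta=(x_0,\xi_0,z_0)\in T$ and $E>0$. Suppose that $\zeta\in\Lambda_f$ with $f\in\F$ as in \eqref{eq:parab}. Let $v$ lie in the tangent cone at $x_0$ of the common zero set of all polynomials of degree $\le E$ that vanish on $T_f$. Then the $2m$-vector $(v,2av)$ is called {\em $E$-rich} for $T$ at $\zeta$.
\end{defi}

\noindent An $E$-rich vector is also $E'$-rich for $E'\le E$. We use the symplectic form $\omega((x,\xi),(x',\xi'))=\xi\cdot x'-x\cdot\xi'$.

We pass to characteristic $p$ by Cassels's embedding theorem \cite{Ca}. It states that, given finitely many nonzero elements of a finitely generated field of characteristic zero, there are infinitely many primes $p$ for which the field embeds in $\Q_p$ with those elements becoming units. We apply it to the coefficients of $\F$, the coordinates of the nodes, and the coordinates of finitely many complex vectors. We then reduce modulo $p$ and work over $k=\overline{\mathbb F}_p$.

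For fixed $E$, richness is a first-order condition on these data, uniformly over algebraically closed fields. Indeed, the Zariski closure that defines the tangent cone has degree bounded in terms of $m$ and $E$. By elimination of quantifiers, richness depends only on which of finitely many integer polynomials in the data vanish. We include their nonzero values among the units. {\em Hence we may take $p$ arbitrarily large and assume that reduction preserves richness of the chosen vectors, for all sets $T$ and finitely many $E$.} We may likewise assume that it preserves linear independence, nonvanishing of $\omega$, and distinctness of nodes.

\begin{lemma}\label{lem:fermat}
For $f\in\Z_p[x]$ of degree $\le2$ put
\[ w_f(x)=\frac{f(x)^p-f(x_1^p,\ldots,x_m^p)}{p}\in\Z_p[x]. \]
Then $\deg w_f\le2p$ and, modulo $p$,
\[ dw_f\equiv f^{p-1}df-\sum_j(\partial_jf)^p\,x_j^{p-1}\,dx_j . \]
If $\zeta=(x_0,\xi_0,z_0)\in\Lambda_f\cap\Z_p^n$, then $w_f(x_0)$ modulo $p$ depends only on $\zeta$.
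\end{lemma}
\pf Integrality and the formula for $dw_f$ follow from the congruence $g(x)^p\equiv g(x^p)$ for $g\in\Z_p[x]$, where $x^p=(x_1^p,\ldots,x_m^p)$. Since $x_0^p\equiv x_0$, Taylor's formula gives $f(x_0^p)\equiv z_0+\xi_0\cdot(x_0^p-x_0)$ modulo $p^2$. Therefore
\[ w_f(x_0)\equiv\frac{z_0^p-z_0}{p}-\xi_0\cdot\frac{x_0^p-x_0}{p}\pmod p, \]
as claimed.\eproof

\noindent On $k^{n+1}$, with coordinates $(x,\xi,z,w)$, consider the forms
\[ \alpha=dz-\xi\cdot dx,\qquad \beta=z^{p-1}dz-\sum_j\xi_j^p\,x_j^{p-1}dx_j,\qquad \eta=dw-\beta . \]
By the lemma, $\alpha$ and $\eta$ vanish on each lifted leaf $\widehat\Lambda_f=\{(x,\nabla f,f,w_f)\}$. Moreover, each node has a single lift that lies on the lifts of all its leaves. We identify the node with this lift. No more arithmetic will be needed.

\section{Orders of vanishing}\label{sec:order}

Consider the vector fields
\begin{gather*}
X_j=\partial_{x_j}+\xi_j\partial_z+(\xi_jz^{p-1}-\xi_j^px_j^{p-1})\partial_w,\\
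Y_j=\partial_{\xi_j},\qquad Z=\partial_z+z^{p-1}\partial_w .
\end{gather*}
Together they span $\ker\eta$. The $X_j,Y_j$ span $\ker\alpha\cap\ker\eta$, whose elements we call {\em horizontal}. The only nonzero brackets among these fields and $\partial_w$ are $[Y_j,X_j]=Z$. The operator $Z^p$ is a derivation, and evaluating it on the coordinates gives
\begin{equation}\label{eq:Zp}
Z^p=-\partial_w .
\end{equation}
The {\em degree} of a polynomial on $k^{n+1}$ is computed by giving $x,\xi,z,w$ the degrees $1,1,2,2p$. Let $\Pol_A$ be the space of polynomials of degree $\le A$. All our vector fields preserve $\Pol_A$, and its elements restrict to $\widehat\Lambda_f$ as polynomials in $x$ of degree $\le A$.

Orders of vanishing use a different weight for $w$. Let $\gamma=\gamma(d)\le\frac14$ be a positive constant that will be fixed in Section~\ref{sec:base}, and let $\kappa$ be a multiple of $4$ with $\gamma p/2\le\kappa\le\gamma p$. At a point $q=(x_0,\xi_0,z_0,w_0)$ introduce the coordinates
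\begin{gather*}
y=(x',\xi')=(x-x_0,\xi-\xi_0),\\
z'=z-z_0-\xi_0\cdot x'-\tfrac12\xi'\cdot x',\qquad w'=w-w_0-\phi .
\end{gather*}
Here $\phi(x,z)$ is a polynomial that vanishes at $q$, chosen so that the coefficients of $d\phi-\beta$ have multiplicity $\ge p-1$ at $q$. One obtains it by integrating the Taylor polynomial of $\beta$ of degree $p-2$.

Give $y,z',w'$ the {\em weights} $1,2,\kappa$, and let $\ord_qP$ be the least weight of a monomial of $P$ in these coordinates. A nonzero polynomial that does not involve $w$ has order at most its degree. If $q\in\widehat\Lambda_f$, then
\begin{equation}\label{eq:leaf}
\widehat\Lambda_f=\{\xi'=2ax',\ z'=0,\ w'=\psi(x')\},
\end{equation}
where $\psi$ has multiplicity $\ge p$ at $0$, because $\eta=0$ on $\widehat\Lambda_f$.

Regard $(y,z',w')$ as a point of the group with law
\[ (y_1,z_1,w_1)(y_2,z_2,w_2)=(y_1+y_2,\ z_1+z_2+\tfrac12\omega(y_1,y_2),\ w_1+w_2) \]
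and dilations $\delta_t(y,z',w')=(ty,t^2z',t^\kappa w')$. For $v\in k^{2m}$ the left and right invariant fields are
\[ L_v=\partial_v+\tfrac12\omega(y,v)\partial_{z'},\qquad R_v=\partial_v-\tfrac12\omega(y,v)\partial_{z'} . \]
Each $X_j$ or $Y_j$ equals the corresponding $L_v$ plus a term $g\,\partial_{w'}$ with $\ord_qg\ge p-1\ge\kappa$. So it lowers the order by at most one, and acts on the lowest part as $L_v$ does.

A {\em word} is a product of fields $X_j,Y_j$, of weight $1$, and $\partial_w$, of weight $\kappa$. For $\sigma\le p$ we have
\begin{equation}\label{eq:words}
\ord_qP\ge\sigma\iff \Wd P(q)=0\ \text{ for all words $\Wd$ of weight }<\sigma .
\end{equation}
Indeed, a nonzero form of weight $<p$ can be reduced to a nonzero constant by applying first a power of the commutator $\partial_{z'}$, and then fields $L_v$ and $\partial_{w'}$.

The {\em cone} of a closed set $B$ at $q$ is the fiber over $t=0$ of the closure of $\{(g,t):t\ne0,\ \delta_tg\in B\}$. If $G$ vanishes on $B$, then the lowest part of $G$ vanishes on the cone. If $B$ is irreducible and contains $q$, then its cone has pure dimension $\dim B$.

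Let $T$ be a nonempty set of nodes, and fix $A$. Put
\[ \K(\sigma)=\{P\in\Pol_A:\ \ord_\zeta P\ge\sigma\text{ for all }\zeta\in T\}. \]
Let $h(\sigma)$ be the codimension of $\K(\sigma)$ in $\Pol_A$, and let $B(\sigma)$ be its common zero set. We add a subscript $T$ when needed.

Order the nodes once and for all. For an integer $0\le\sigma<p$, consider those $P\in\K(\sigma)$ that have order $>\sigma$ at all nodes of $T$ preceding $\zeta$. Let $\M_\zeta^\sigma$ be the space of their parts of weight $\sigma$ at $\zeta$. The sum $\bigoplus_\sigma\M_\zeta^\sigma$ is stable under $L_v$, $\partial_{z'}$ and $\partial_{w'}$.

Choose any basis for the variables $y$, and order monomials lexicographically with $z'$ first. Let $M_\zeta$ be the set of leading monomials of the elements of the spaces $\M_\zeta^\sigma$, and let $M_\zeta^{<\sigma}$ consist of those of weight $<\sigma$. Then
\begin{equation}\label{eq:sum}
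h(\sigma)=\sum_{\zeta\in T}|M_\zeta^{<\sigma}|\qquad(\sigma\le p).
\end{equation}
The summands do not depend on the bases, and can only decrease when $T$ is enlarged.

If $v$ is a basis vector whose variable occurs in the leading monomial of a form, then $L_v$ and $R_v$ act on that leading monomial as $\partial_v$ does. All exponents are less than $p$. This has two consequences. First, $M_\zeta$ is closed under taking divisors. Second, if $R_v^j$ kills all the spaces $\M_\zeta^\sigma$, then the exponent of that variable in $M_\zeta$ is less than $j$. The same holds for $\partial_{z'}$ and $\partial_{w'}$.

\begin{lemma}\label{lem:box}
Let $M$ be a set of monomials in at most $n+1$ variables of positive weights, closed under taking divisors. Suppose that the $i$th variable contributes weight at most $s_i$ to each element of $M$. Then for $\sigma>0$,
\[ |M|\les|M^{<\sigma}|\prod_i(1+s_i/\sigma). \]
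\end{lemma}
\pf Consider the box of exponents in which each variable contributes weight $<\sigma/(n+1)$, and tile the set of all exponents by its translates. At most $C\prod(1+s_i/\sigma)$ tiles meet $M$. Translating a tile back to the origin maps its part of $M$ injectively into $M^{<\sigma}$.\eproof

\begin{lemma}\label{lem:nil}
Let $\zeta\in T$ and $F\in\M_\zeta^\sigma$, and let $s\ge1$ be an integer.
\begin{enumerate}
\item[i)] Let $(v,b,c)$ lie in the cone of $B(s)$ at $\zeta$. Let $\Theta$ be one of $R_v$, $b\partial_{z'}$, $c\partial_{w'}$, with weight $e=1,2,\kappa$ respectively. Then $\Theta^jF=0$ whenever $je\ge15s$.
\item[ii)] If $v$ is $E$-rich for $T$ at $\zeta$ and $s\ge(m+1)A/E$, then $(v,0,0)$ lies in the cone of $B(s)$ at $\zeta$.
\item[iii)] If $R_u^jF=R_v^jF=0$ and $\omega(u,v)\ne0$, then $\partial_{z'}^{2j}F=0$.
\end{enumerate}
\end{lemma}
\pf i) We may assume that $\sigma\ge s$. Let $F$ come from $P\in\K(\sigma)$, and put $g=(v,b,c)$. A word of weight $\le\sigma-s$ maps $P$ into $\K(s)$, so the corresponding left invariant derivative of $F$ vanishes at $g$. Thus $F(g\,\cdot)$ has no terms of weight $\le\sigma-s$. By homogeneity,
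\[ F(\delta_tg\,\cdot)=\exp(tR_v+t^2b\partial_{z'}+t^\kappa c\partial_{w'})F \]
has degree $<s$ in $t$. The series ends before its $p$th term, since $\sigma<p$.

The three operators commute, so such degree bounds add when exponentials are composed. Composing those with parameters $t,it,-t,-it$, where $i^2=-1$, gives degree $<4s$ for $\exp(4t^\kappa c\partial_{w'})F$. Cancelling the last operator gives degree $<5s$ for $\exp(tR_v+t^2b\partial_{z'})F$. The parameters $\pm t$ then give degree $<10s$ for $\exp(2t^2b\partial_{z'})F$. Cancelling again gives degree $<15s$ for $\exp(tR_v)F$.

ii) Let $f$ be as in Definition~\ref{def:rich}, and let $G$ be the restriction of some $P\in\K(s)$ to $\widehat\Lambda_f$. It has degree $\le A$, and multiplicity $\ge s$ on $T_f$ by \eqref{eq:leaf}. Take a power $r\ge s$ of $p$, put $j=\lceil mr/s\rceil$, and write
\[ G^j=\sum_{0\le\nu_1,\ldots,\nu_m<r}x^\nu G_\nu^{\,r}. \]
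For $x_0\in T_f$, the left side lies in the ideal generated by the $(x_i-x_{0i})^r$. The monomials $x^\nu$ form a basis modulo this ideal, so $G_\nu(x_0)=0$. Also $\deg G_\nu\le jA/r\le E$. Hence $G$ vanishes on the zero set in Definition~\ref{def:rich}. The lift of that set to $\widehat\Lambda_f$ therefore lies in $B(s)$. The claim follows from \eqref{eq:leaf}, as $\kappa<p$.

iii) We may assume that $2j\le p$. The operator $\Omega=[R_u,R_v]=-\omega(u,v)\partial_{z'}$ is central, and for $0\le l<j$,
\[ R_u^{j+l}R_v^j=\sum_{i=0}^jc_i\,R_v^i\,\Omega^{j-i}R_u^{l+i},\qquad c_0=\frac{(j+l)!}{l!}\ne0 . \]
Apply this to $\Omega^{j-1-l}F$. Downward induction on $l$ gives $\Omega^{2j-1-l}R_u^lF=0$. Now take $l=0$.\eproof

\noindent In particular, the variable of an $E$-rich basis vector has exponent $\les1+A/E$ in $M_\zeta$. So does $z'$, if there are two $E$-rich vectors with $\omega(u,v)\ne0$.

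The following notion expresses the independence of $w$ from the other coordinates.

\begin{defi}
Let $D\ge1$ be an integer and $A=4pD$. A node $\zeta\in T$ is {\em good} for $T$ if every $P=\sum_jP_j(x,\xi,z)w^j\in\K_T(p/2)$ satisfies $\ord_\zeta P_j\ge p/8$ for all $j$.
\end{defi}

\noindent We always take $p$ large in terms of $D$. Since $\deg_wP\le2D<p$, each $P_j$ is a combination of the $\partial_w^iP$ with coefficients in $k[w]$. By \eqref{eq:words} and Leibniz's rule, $\zeta$ is good provided that
\begin{equation}\label{eq:crit}
\Wd\,\partial_w^iP(\zeta)=0
\end{equation}
for all $P\in\K_T(p/2)$, all $i$, and all words $\Wd$ in the $X_j,Y_j$ of length $<p/8$.

Let $H_T(D)$ be the dimension of the space of restrictions to $T$ of polynomials in $(x,\xi,z)$ of degree $\le D$.

\begin{lemma}\label{lem:count}
Let $D\ge1$ be an integer, and in i) and ii) let $A=4pD$.
\begin{enumerate}
\item[i)] Suppose that at each node of $T$ there are $l$ independent vectors, the $\nu$th of which is $E_\nu$-rich, where $E_\nu\le p$. Then
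\[ h_T(p/2)\les p^n|T|\prod_{\nu\le l}(D/E_\nu). \]
\item[ii)] If all nodes of $T'\subset T$ are good for $T$, then $h_T(p/2)\gtrsim p^nD\,H_{T'}(D)$.
\item[iii)] Suppose that at each node of $T$ there is a basis of $k^{2m}$ whose $\nu$th vector is $E_\nu$-rich, and there are $D$-rich vectors $u,v$ with $\omega(u,v)\ne0$. Then
\[ H_T(D)\gtrsim D\prod_{\nu\le2m}\min(D,E_\nu). \]
\end{enumerate}
\end{lemma}
\pf i) Complete the vectors to a basis. In $M_\zeta$ their variables have exponents $\les pD/E_\nu$, and $w'$ has exponent $\le p/\kappa\les1$. The remaining exponents are less than $p$. Now use \eqref{eq:sum}.

ii) Choose $H_{T'}(D)$ polynomials $Q_\mu(x,\xi,z)$ of degree $\le D$ that are independent on $T'$. Consider the polynomials
\[ P=\sum_{j\le D}\sum_\mu G_{j\mu}\,Q_\mu^p\,w^j\in\Pol_A, \]
where the $G_{j\mu}(x,\xi,z)$ have degree $<p/8$. There are $\gtrsim p^nDH_{T'}(D)$ parameters. Suppose that $P\in\K_T(p/2)$, and let $\zeta\in T'$. The node $\zeta$ is good, and $Q_\mu^p-Q_\mu(\zeta)^p$ has order $\ge p$. Hence $\sum_\mu G_{j\mu}Q_\mu(\zeta)^p$ has order $\ge p/8$ at $\zeta$, and so is the zero polynomial. The matrix $(Q_\mu(\zeta)^p)$ has the same rank as $(Q_\mu(\zeta))$. Therefore all $G_{j\mu}$ vanish.

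iii) This time take $\sigma=\lfloor(p-1)/D\rfloor$ and $A=\sigma D<p$. Then $\Pol_A$ does not involve $w$, and $\K(A+1)=0$. By \eqref{eq:sum} and Lemmas \ref{lem:box} and \ref{lem:nil},
\[ (\sigma D)^n\les h(A+1)\les h(\sigma)\prod_{\nu\le2m}\max(1,D/E_\nu). \]
It remains to see that $h(\sigma)\le\sigma^nH_T(D)$. Use a monomial order on $k[x,\xi,z]$ that refines degree, and let $\mu$ be the exponent of a monomial of degree $\le A$. If $\lfloor\mu/\sigma\rfloor$ is the leading exponent of a polynomial $Q$ vanishing on $T$, then $\mu$ is the leading exponent of a multiple of $Q^\sigma$ that lies in $\K(\sigma)$. Only $H_T(D)$ values of $\lfloor\mu/\sigma\rfloor$ are not of this kind.\eproof

\section{Covering the tangent pairs}

When both leaves through each node are rich in all directions, goodness follows directly from \eqref{eq:Zp}. This is enough for the covering theorem.

\medskip\noindent\underline{Proof of Theorem~\ref{thm:cover}:} Let $E=CN^{1/(m+2)}$ with $C$ large. We claim that every nonempty $\F'\subset\F$ has a member $f$ for which the $x$-coordinates of its nodes with other members of $\F'$ are zeros of a nonzero polynomial of degree $\le E$.

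Suppose not. For each $f\in\F'$ select $\les E^m$ of these nodes that already lie in no such zero set, and let $T$ be the set of all selected nodes. Then $|T|\les NE^m$. Every node of $T$ lies on two leaves of $\F'$, on each of which all directions are $E$-rich. So each node has a basis of $E$-rich vectors. Reduce modulo a large prime.

Put $D=\lfloor c_1E\rfloor$ and $A=4pD$, with $c_1=c_1(d)$ small. An element of $M_\zeta$ of weight $<\kappa$ does not involve $w'$, and hence has weight $\les1+c_1p$ by Lemma~\ref{lem:nil}. For small $c_1$ there is thus no element of weight $\kappa-1$. By \eqref{eq:sum}, $\K(\kappa-1)=\K(\kappa)$.

It follows that $\K(\kappa)$ is stable under the $X_j$ and $Y_j$. It is then stable under $Z$, and under $\partial_w$ by \eqref{eq:Zp}. Since $\K(p/2)\subset\K(\kappa)$, condition \eqref{eq:crit} holds at every node. Lemma~\ref{lem:count}, with $l=0$ in part i), now gives
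\[ D^{2m+2}\les D\,H_T(D)\les|T|\les NE^m . \]
This is false for large $C$, and the claim follows.

Remove the members of $\F$ one at a time by means of the claim. Each tangency is covered by the polynomial of whichever of its two leaves is removed first. These polynomials may be taken real. Finally, $x=(\be_1,\ldots,\be_m)/(1-\be_d)$ and $\be=(\bc-\by)/r$. So clearing denominators turns a nonzero polynomial of degree $\le E$ in $x$ into a polynomial of degree $\le E$ in $\by$ that is not identically zero on the sphere. Multiply the polynomials that belong to the two orientations.\eproof

\section{Base loci and the Cartier operator}\label{sec:base}

For Theorem~\ref{thm:triple} we must find good nodes when only two rich directions $u,v$ with $\omega(u,v)\ne0$ are available. Heuristically, the base locus $B(\sigma)$ should look like a smooth variety at a typical node. Its tangent space contains $u$ and $v$, so $\alpha$ does not vanish on it. Then $\beta$ is not exact on it, so $\eta$ does not vanish either, and one can differentiate in $w$ along the base locus. We make this precise by comparing two estimates for the growth of $h(\sigma)$. The first tool is a form of B\'ezout's theorem, proved with the classical B\'ezoutian; compare \cite{SS}, \cite{CP}.

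\begin{lemma}\label{lem:bez}
Let the ideal $I$ be generated by a subspace of $\Pol_A$ of codimension $h$. Then the sum of the lengths $\dim_k{\mathcal O}_q/I{\mathcal O}_q$ over the isolated zeros $q$ of $I$ is $\les h$.
\end{lemma}
\pf The isolated zeros of $I$ remain isolated for $n+1$ generic elements $f_0,\ldots,f_n$ of the subspace. Let ${\mathcal A}$ be the product of the rings ${\mathcal O}_q/(f_0,\ldots,f_n)$ over these zeros. With two sets of variables $U,V$, write
\[ f_i(U)-f_i(V)=\sum_jc_{ij}(U,V)(U_j-V_j),\qquad\deg c_{ij}\le A, \]
and view $\Delta=\det(c_{ij})$ as an element of ${\mathcal A}\otimes{\mathcal A}$. Cramer's rule gives $(U_j-V_j)\Delta=0$. So $J=\{(1\otimes\ell)\Delta:\ell\in{\mathcal A}^*\}$ is an ideal of ${\mathcal A}$.

If $J$ were proper, then $\Delta(q,V)=0$ in ${\mathcal A}$ for one of the zeros $q$. This contradicts Wiebe's theorem \cite[\S2.3]{BH}: if a regular sequence $f_i=\sum_jc_{ij}t_j$ of maximal length is expressed in regular parameters $t_j$ of a regular local ring, then $\det(c_{ij})$ generates the socle of the quotient by $(f_i)$, and in particular is nonzero there.

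Thus $J={\mathcal A}$, and $\Pol_{(n+1)A}$ maps onto ${\mathcal A}$. The sum of the lengths is therefore at most the number of standard monomials of $I$ of degree $\le(n+1)A$, for an order that refines degree. At most $h$ of them have degree $\le A$. Now apply Lemma~\ref{lem:box}.\eproof

\begin{lemma}\label{lem:good}
There are positive constants $\gamma$ and $c_0\le1$, depending only on $d$, with the following property. Let $D$ be an integer with $1\le D\le c_0E$, and let $p$ be large in terms of $D$. Suppose that $T\ne\emptyset$, and that at each node of $T$ there are $E$-rich vectors $u,v$ with $\omega(u,v)\ne0$. Then some node is good for $T$.
\end{lemma}
\pf Let $A=4pD$. Let $\rho\ge2$ be a large integer depending on $d$, and define integers $\kappa=\sigma_0<\sigma_1<\dots<\sigma_n$ by
\begin{equation}\label{eq:scales}
\sigma_{j+1}/\sigma_j=\rho\,(\sigma_n/\sigma_{j+1})^n .
\end{equation}
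The ratio $\sigma_n/\sigma_0$ depends only on $\rho$ and $d$. Fix $\gamma$ so that $\sigma_n\le p/4$, and then $c_0$ so that $\kappa\ge(m+1)A/E$. Implicit constants in this proof do not depend on $\rho$ or $\gamma$. Assume that no node is good.

\medskip\noindent\underline{Step 1:} {\em The forms $\eta$ and $\alpha$ vanish on the smooth part of every irreducible variety $W\subset B(\sigma_n)$ that contains a node of $T$.}

Suppose that $\eta\ne0$ on $W$. Then $W$ has a rational tangent vector field of the form $\partial_w$ plus a combination of the $X_j,Y_j,Z$. So if $G$ and all of $X_jG$, $Y_jG$, $ZG$ vanish on $W$, then $\partial_wG$ does too.

Let $P\in\K(p/2)$. Words of weight $\le p/4$ map $P$ into $\K(\sigma_n)$. By induction on $i$, the polynomial $\Wd\,\partial_w^iP$ vanishes on $W$ for all words $\Wd$ in the $X_j,Y_j$ of length $\le p/4-2i$. Only $i\le2D$ matters, so \eqref{eq:crit} holds at the node on $W$. This is contrary to our assumption.

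Hence $\beta=dw$ on $W$. Cartier's isomorphism \cite[Th\'eor\`eme 1.2]{DI} implies that on a smooth variety over $k$, the form $\sum f_i^pg_i^{p-1}dg_i$ is exact only if $\sum f_i\,dg_i=0$. Therefore $\alpha=0$ on $W$.

\medskip
In particular, these varieties have horizontal tangent spaces and dimension $\le2m=n-1$. The local dimension $\dim_\zeta B(\sigma_j)$ is nondecreasing in $j$. So $T$ is covered by at most $n^2$ sets
\[ T'=\{\zeta\in T:\ \dim_\zeta B(\sigma_j)=\dim_\zeta B(\sigma_{j+1})=K\}. \]
Fix one of them. Let ${\mathcal W}$ be the set of $K$-dimensional components of $B(\sigma_j)$ that meet $T'$. They cover $T'$, and each is also a component of $B(\sigma_{j+1})$.

Embed $k^{n+1}$ in projective space by $\Pol_A$, and let $d_W$ be the degree of the closure of the image of $W\in{\mathcal W}$. The degree of a variety exceeds its codimension in its linear span. So the restriction of $\Pol_A$ to $W$ has dimension at most $d_W+K\les d_W$.

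\medskip\noindent\underline{Step 2:} {\em One has}
\begin{equation}\label{eq:two}
h_{T'}(\sigma_j)\les\frac{\sigma_j^{\,n+1-K}}{\kappa}\sum_{\mathcal W}d_W,\qquad
\frac{\sigma_{j+1}^{\,n+1-K}}{\kappa}\sum_{\mathcal W}d_W\les h_T(\sigma_{j+1}).
\end{equation}

For the first inequality fix $W$. Select $2m-K$ of the fields $X_i,Y_i$ that complement the generic tangent space of $W$ in the horizontal space. There are $\les\sigma_j^{n+1-K}/\kappa$ ordered monomials of weight $<\sigma_j$ in the selected fields, $Z$ (of weight $2$) and $\partial_w$. Suppose that each of them maps $P$ to a polynomial that vanishes on $W$. We claim that every word of weight $<\sigma_j$ then does the same.

Use induction on the weight, and within each weight on the number of unselected letters. Reordering a word preserves its weight and does not increase that number. So it is enough to treat $V\Wd$ with $V$ unselected. Along $W$, the field $V$ is a tangent field plus a combination of selected fields. The tangent field kills $\Wd P$, which vanishes on $W$, and the other terms have fewer unselected letters. This proves the claim. By \eqref{eq:words}, $P$ has order $\ge\sigma_j$ at all nodes on $W$. Each monomial imposed $\les d_W$ linear conditions, and the first inequality follows.

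For the second inequality take generic $g_1,\ldots,g_K\in\Pol_A$. They cut each $W$ transversally in $d_W$ smooth points, which lie on no other component of $B(\sigma_{j+1})$. Each such point $q$ is an isolated zero of the ideal $I$ generated by $\K(\sigma_{j+1})$ and the $g_i$. By \eqref{eq:words}, the elements of $\K(\sigma_{j+1})$ have order $>\sigma_{j+1}-\sigma_j\ge\sigma_{j+1}/2$ at $q$.

The tangent space of $W$ at $q$ is horizontal. So the equations $g_i=0$ express $K$ of the variables $y$ as power series, without constant terms, in the other $n+1-K$ variables. This substitution does not lower orders. Hence the monomials of weight $\le\sigma_{j+1}/2$ in the other variables are independent in ${\mathcal O}_q/I{\mathcal O}_q$. There are $\gtrsim\sigma_{j+1}^{n+1-K}/\kappa$ of them, and Lemma~\ref{lem:bez} gives the second inequality.

\medskip\noindent\underline{Step 3:} {\em The cone of $W\in{\mathcal W}$ at a node does not contain the point $(y,z',w')=(0,1,0)$.}

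Let $\overline W$ be the closure of the projection of $W$ to $k^n$. Since $dw=\beta$ on $W$, the extension $k(W)/k(\overline W)$ is finite and separable. So $\dim\overline W=K$, and $\alpha=0$ on the smooth part of $\overline W$. Intersecting with $K$ products of $A/2$ generic affine functions of $(x,\xi,z)$ shows that $d_W\ge(A/2)^K\deg\overline W$. By \eqref{eq:two} and the bound $\dim\Pol_A\les A^{n+1}/p$, the degree of $\overline W$ is bounded in terms of $d$, $\gamma$ and $D$. In particular it is bounded independently of $p$.

Suppose the statement is false. Then the closure of $\{(g,t):t\ne0,\ \delta_tg\in\overline W\}$ contains the point $g=(0,1)$, $t=0$. This closure also has bounded degree. Generic hyperplanes through the point cut out a curve of bounded degree, at whose general point $t\ne0$ and $\delta_tg$ is a smooth point of $\overline W$.

On a branch of the curve at our point, let $t$ vanish to order $e$. For large $p$ we have $0<2e<p$. The coordinate $z'$ of $\delta_tg$ has order exactly $2e$, while its coordinates $y$ have order $>e$. So $\alpha=dz'-\frac12\omega(y,dy)$ has order exactly $2e-1$ on the branch. This contradicts $\alpha=0$.

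\medskip\noindent\underline{Step 4:} Let $\zeta\in T'$ lie on $W\in{\mathcal W}$. Consider the linear span of the $z'$-axis and of the homogeneous components of all points of the cone of $W$ at $\zeta$. This space contains the $K$-dimensional cone, and is not equal to it by Step~3. Its dimension is therefore at least $K+1$.

Choose a basis of this space among the vectors that span it. Lemma~\ref{lem:nil}\,i) applies to the components of points of the cone. For the $z'$-axis, apply ii) and i) of that lemma to $u$ and $v$, and then use iii). We find that in suitable coordinates $K+1$ variables contribute weight $\les\sigma_j$ to each element of $M_\zeta$. Here $M_\zeta$ is formed with respect to $T$. By Lemma~\ref{lem:box}, \eqref{eq:sum}, \eqref{eq:two} and \eqref{eq:scales},
\begin{align*}
\sum_{\zeta\in T'}|M_\zeta^{<\sigma_n}|&\les\Bigl(\frac{\sigma_n}{\sigma_j}\Bigr)^{n-K}h_{T'}(\sigma_j)\\
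&\les\Bigl(\frac{\sigma_n}{\sigma_j}\Bigr)^{n-K}\Bigl(\frac{\sigma_j}{\sigma_{j+1}}\Bigr)^{n+1-K}h_T(\sigma_n)\le\rho^{-1}h_T(\sigma_n).
\end{align*}
Summing over the sets $T'$ gives $h_T(\sigma_n)\les\rho^{-1}h_T(\sigma_n)$. Since $h_T(\sigma_n)\ge1$, this is impossible for large $\rho$.\eproof

\section{Counting triple contacts}\label{sec:triple}

We now prove Theorem~\ref{thm:triple}. The case $m=1$ follows from the proof of Theorem~\ref{thm:cover}, so let $m\ge2$. Let $T_0$ be the set of nodes that lie on at least three leaves, and assume that it is nonempty. For $\zeta\in T_0$ choose three such leaves, given by $f_1(\zeta),f_2(\zeta),f_3(\zeta)$. Fix a large integer $L$ and put $\lambda=N^{1/L}$.

We first find out on which subvarieties of the leaves the nodes concentrate. Let $T\subset T_0$, and let
\[ e=(e_{11},\ldots,e_{1m},e_{21},\ldots,e_{3m})\in\{0,\ldots,L\}^{3m}. \]
A {\em system of flags of type $e$} on $T$ assigns to each $\zeta\in T$ and $i\in\{1,2,3\}$ a chain
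\[ \C^m=W_{i0}(\zeta)\supset W_{i1}(\zeta)\supset\dots\supset W_{im}(\zeta)=\{x(\zeta)\} \]
of varieties that are defined and irreducible over $\R$, with $\dim W_{ij}(\zeta)=m-j$. We require that for all $f,i,j$, the distinct varieties $W_{ij}(\zeta)$ with $f_i(\zeta)=f$ have total degree at most $\lambda^{e_{i1}+\dots+e_{ij}}$.

Chains constructed down to some level can always be completed, with the remaining entries $e_{ij}$ equal to $L$. Indeed, one can cut by real hyperplanes through $x(\zeta)$, and a leaf has at most $N=\lambda^L$ nodes. In particular $T_0$ carries a system of flags.

Let ${\rm rank}(e)$ be the position of $e$ in lexicographic order, and put $\Gamma=10m(L+1)$. Choose $T$ and a system of flags on it so as to maximize $|T|\,\Gamma^{-{\rm rank}(e)}$. Then $|T_0|\le C_{d,L}|T|$. Put $t=|T|/N$ and $E_{ij}=\lambda^{e_{ij}-1}$. The degree condition with $j=m$ gives
\begin{equation}\label{eq:t}
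\prod_{j}E_{ij}\ge\lambda^{-m}t\qquad(i=1,2,3).
\end{equation}
Call $T'\subset T$ {\em saturated} if, for all $\zeta\in T'$ and all $i,j$, every polynomial of degree $\le E_{ij}$ that vanishes on $T'_{f_i(\zeta)}$ also vanishes on $W_{i,j-1}(\zeta)$.

\begin{lemma}\label{lem:sat}
Every subset of $T$ becomes saturated after the removal of at most $3m|T|/\Gamma$ nodes.
\end{lemma}
\pf Remove offending nodes one at a time. Let $T''$ be the set of those removed because of a given pair $(i,j)$. If it is nonempty then $e_{ij}\ge1$, since a nonzero constant has no zeros.

Group the nodes of $T''$ according to $f=f_i(\zeta)$ and $W=W_{i,j-1}(\zeta)$. Consider the polynomial responsible for the first removal in a group. It may be taken real. It vanishes at $x(\zeta)$ for every $\zeta$ in the group, but not on $W$. Use the components of its intersection with $W$ as new varieties $W_{ij}(\zeta)$, and complete these chains. Keep the chains for the other two values of $i$. By B\'ezout's theorem this is a system of flags on $T''$ in which $e_{ij}$ has dropped by one and all earlier entries are unchanged. By maximality, $|T''|\le|T|/\Gamma$.\eproof

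\noindent Fix $\zeta\in T$, and let $a_i$ be the leading coefficient of $f_i(\zeta)$. Let ${\mathcal C}_{ij}\subset\C^{2m}$ be the image under $v\mapsto(v,2a_iv)$ of the tangent cone of $W_{i,j-1}(\zeta)$ at $x(\zeta)$. Its vectors are $E_{ij}$-rich for every saturated set that contains $\zeta$. Since $\dim{\mathcal C}_{ij}=m-j+1$, we can choose $v_{ij}\in{\mathcal C}_{ij}$ so that $v_{i1},\ldots,v_{im}$ are independent.

Let $U_i(E)$ be the span of those ${\mathcal C}_{ij}$ for which $E_{ij}\ge E$. Let $E_*(\zeta)$ be the largest $E\in\{\lambda^{-1},1,\ldots,\lambda^{L-1}\}$ for which $\omega$ does not vanish identically on $U_1(E)+U_2(E)+U_3(E)$. It exists because the sum is all of $\C^{2m}$ for $E=\lambda^{-1}$. We have the following three facts.
\begin{enumerate}
\item[(a)] The vectors $v_{1j}$ and $v_{2j}$ together form a basis, since $a_1\ne a_2$.
\item[(b)] The union of the ${\mathcal C}_{ij}$ with $E_{ij}\ge E_*(\zeta)$ contains vectors $u,v$ with $\omega(u,v)\ne0$.
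\item[(c)] The vectors $v_{ij}$ with $E_{ij}>E_*(\zeta)$, $i=1,2,3$, are independent.
\end{enumerate}
To see (c), note that
\[ \omega\bigl((v,2a_iv),(v',2a_{i'}v')\bigr)=2(a_i-a_{i'})\,v\cdot v'. \]
So the projections to $\C^m$ of the three spaces $U_i(\lambda E_*(\zeta))$ are mutually orthogonal. They are complexifications of real subspaces, and hence their sum is direct. This is the only place where the third leaf and the reality of the spheres are needed.

Choose $T^*\subset T$ with $|T^*|\ge|T|/(L+1)$ on which $E_*(\zeta)$ has a constant value $E_*$. Put
\[ D=\max(1,\lfloor c_0E_*\rfloor),\qquad r_i=\prod_j\max(1,E_{ij}/E_*),\qquad s_i=\prod_j\min(E_*,E_{ij}). \]
Now reduce modulo a large prime $p$ as in Section~\ref{sec:lift}, keeping the vectors in (a)--(c) and their properties. Let $A=4pD$. Let $T_1\subset T^*$ be the saturated set given by Lemma~\ref{lem:sat}. Since $D\le\lambda E_*$, fact (c) and Lemma~\ref{lem:count}\,i) yield
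\begin{equation}\label{eq:upper}
h_{T_1}(p/2)\les\frac{\lambda^{2m}\,p^n\,|T|}{r_1r_2r_3}.
\end{equation}
We claim that
\begin{equation}\label{eq:lower}
h_{T_1}(p/2)\gtrsim p^n\,E_*^2\,s_1s_2 .
\end{equation}

\noindent\underline{Case 1:} $c_0E_*<1$. The right side of \eqref{eq:lower} is then $\les p^n$. The set $T_1$ is nonempty, so $\K_{T_1}(p/2)$ contains no nonzero polynomial in $(x,\xi,z)$ of degree $<p/2$. This gives the claim.

\smallskip\noindent\underline{Case 2:} $c_0E_*\ge1$, so that $D\sim E_*$. A node that is good for a subset of $T_1$ is good for $T_1$. By (b) and Lemma~\ref{lem:good}, the nodes that are not good for $T_1$ therefore contain no nonempty saturated set. By Lemma~\ref{lem:sat} there are at most $3m|T|/\Gamma$ of them.

Apply Lemma~\ref{lem:sat} once more, to the good nodes. This gives a saturated set $T_2$ of good nodes, which is nonempty because $9m/\Gamma<1/(L+1)$. By (a), (b) and Lemma~\ref{lem:count}\,ii), iii),
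\[ h_{T_1}(p/2)\gtrsim p^nD\,H_{T_2}(D)\gtrsim p^nD^2s_1s_2 . \]
This proves \eqref{eq:lower}.

\smallskip
The factor $p^n$ cancels between \eqref{eq:upper} and \eqref{eq:lower}. By \eqref{eq:t} we have $r_is_i\ge\lambda^{-m}t$. Also $s_3\le E_*^m$, $r_3\ge1$ and $m\ge2$, so $r_3E_*^2\ge(r_3s_3)^{2/m}$. Therefore
\[ Nt=|T|\gtrsim\lambda^{-2m}(r_1s_1)(r_2s_2)(r_3s_3)^{2/m}\ge\lambda^{-4m-2}\,t^{2+2/m}. \]
It follows that $t\les\lambda^{4m+2}N^{m/(m+2)}$, and hence
\[ |T_0|\le C_{d,L}\,N^{\frac{2m+2}{m+2}+\frac{4m+2}{L}}. \]
Taking $L\ge(4m+2)/\eps$ proves Theorem~\ref{thm:triple}.\eproof

\section{Lower bounds}\label{sec:ex}

A grid of a standard kind shows that both exponents are sharp. Let $J$ be a large integer. Let $\F$ consist of the polynomials \eqref{eq:parab} with integer coefficients such that
\[ a\in\{1,2,3\},\qquad|b_j|\le6J,\qquad|c|\le4mJ^2 . \]
Then $N\sim J^{m+2}$. Every integer point $(x,\xi,z)\in[1,J]^{2m}\times[1,J^2]$ lies on three leaves, namely those with $b=\xi-2ax$ and $c=z-\xi\cdot x+a|x|^2$.

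By Section~\ref{sec:lift} these polynomials come from oriented spheres. Adding a number $r_0$ to all radii replaces each contact element $(\by,\be)$ by $(\by-r_0\be,\be)$. For a large generic $r_0$ the radii are positive and the points of contact are distinct. We obtain $N$ spheres with at least
\[ J^{2m+2}\sim N^{2-\frac2{d+1}} \]
points of triple tangency. So Theorem~\ref{thm:triple} is optimal up to the factor $N^\eps$.

Now suppose that polynomials $P_S$ of degree $\le E$ cover these tangencies as in Theorem~\ref{thm:cover}. Parametrizing $S$ by $\bc-r\be(x)$ and clearing denominators turns $P_S$ into a nonzero polynomial in $x$ of degree $\le2E$. It has at most $2EJ^{m-1}$ integer zeros in $[1,J]^m$. Hence $J^{2m+2}\le2NEJ^{m-1}$, which forces $E\gtrsim J\sim N^{1/(d+1)}$. So Theorem~\ref{thm:cover} is optimal up to the constant.

\end{document}
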